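\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\def\real{{\mathbb R}}
\def\av#1{\langle #1\rangle}
\def\step#1{\medskip\noindent$\underline{\text{Step #1}}$.\enspace}

\begin{document}

\title{Centered maximal inequalities with optimal constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The centered Hardy-Littlewood maximal operator on $L^p(\real)$ is shown to
have norm $p/(p-1)$ for every $1<p<\infty$, which exceeds the value
conjectured by Dror, Ganguli and Strichartz. The heat and Poisson maximal
operators have the same norm in every dimension. For averages over any
symmetric convex body in dimension $n\ge2$ the norm is strictly larger, and
for balls it tends to $p/(p-1)$ as $n\to\infty$. These results rest on
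one convolution estimate on a discrete multiplicative group. In addition,
for $n\ge3$ a reverse maximal inequality with constant greater than one is
shown to hold exactly when $p<n/(n-2)$.
\end{abstract}
\maketitle

A maximal inequality measures what can be gained by choosing the scale of an
average separately at each point. For a probability density $\varphi$ on
$\real^n$ set $\varphi_t(x)=t^{-n}\varphi(x/t)$ and
\begin{equation*}
M_\varphi f=\sup_{t>0}\ \varphi_t*|f|\ ,
\end{equation*}
and let $C_p(\varphi)$ be the smallest constant, possibly infinite, in
\begin{equation}\label{max}
\|M_\varphi f\|_{L^p(\real^n)}\le C_p(\varphi)\,\|f\|_{L^p(\real^n)}\ .
\end{equation}
Throughout, $1<p<\infty$ and $p'=p/(p-1)$. If $\varphi=\chi_K/|K|$, write
$M_K$ and $C_p(K)$. The Euclidean ball gives the centered Hardy-Littlewood
operator $M$. The aim of this note is to find the norm of $M$ on the line,
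and to decide whether that value persists in higher dimensions. Two classical
upper bounds will be needed. Their short proofs are recalled in the Appendix.

\subsection*{One-sided averages}
(\cite{HL}, \cite{Ri}) For $f\in L^p(\real)$ let
$M^\pm f(x)=\sup_{r>0}\frac1r\int_0^r|f(x\pm y)|\,dy$. Then for $\lambda>0$
\begin{gather}
\lambda\,\big|\{M^\pm f>\lambda\}\big|=\int_{\{M^\pm f>\lambda\}}|f|\,dx\ ,
\label{riesz}\\
\noalign{\vskip6pt}
\|M^\pm f\|_{L^p(\real)}\le p'\,\|f\|_{L^p(\real)}\ .\label{oneside}
\end{gather}

\subsection*{Gaussian averages}
(\cite{Ro}, \cite{St1}) For $\gamma(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$ and $n\ge1$
\begin{equation}\label{heat}
\|M_\gamma f\|_{L^p(\real^n)}\le p'\,\|f\|_{L^p(\real^n)}\ .
\end{equation}

\medskip
On the line, the norm of the uncentered operator was found by Grafakos and
Montgomery-Smith \cite{GM}, and the weak $(1,1)$ constant of the centered
operator by Melas \cite{Me}. Dror, Ganguli and Strichartz \cite{DGS}
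conjectured that the $L^p(\real)$ norm of $M$ is the eigenvalue $c_p$ in
$M(|x|^{-1/p})=c_p|x|^{-1/p}$, that is
\begin{equation}\label{dgs}
c_p=p'\ \max_{\tau\ge1}\ \frac{(\tau+1)^{1/p'}+(\tau-1)^{1/p'}}{2\tau}\ .
\end{equation}
Grafakos, Montgomery-Smith and Motrunich \cite{GMM} proved that $c_p$ is the
optimal constant for functions that are convex on each side of a single peak.
In high dimensions, Stein's theorem bounds the norm of $M$ independently of
$n$ (see \cite{SS}). Ciccone and Wr\'obel \cite{CW} showed that the norms for
Gaussians, balls and spheres have a common limit, which they placed between
$\frac25p'$ and $p'$. To the author's knowledge, neither this limit nor the
norm on the line has been identified before.

One step of the method used here parallels Beckner's work on Pitt's inequality
\cite{Be}. Following Hardy, Littlewood and Herbst \cite{He}, he writes a
positive dilation-invariant operator as a convolution on the multiplicative
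group, and reads off its $L^p$ norm as the $L^1$ norm of the kernel. If this
is done for $M$ in the variable $|x|$, with radius $\tau|x|$, the outcome is
\eqref{dgs}. But there is a better variable. Fix a periodic set $E$, take
copies of it at widely separated scales, and count how many of them a point
avoids before it first falls into one. On functions of this count, $M_\varphi$
dominates a positive convolution, and the kernel has a larger $L^1$ norm.
Separation of scales as a way to model martingales goes back to Bourgain
\cite{Bo} (see also \cite{GMS}). The martingales that arise below are of the
kind known to be extremal for Doob's inequality \cite{DG}.

For a function $F$ that is periodic with respect to a lattice, $\av F$ denotes
its mean over a period. If $F$ is also bounded and non-negative, then (see
the Appendix, section~2)
\begin{gather}
\lim_{N\to\infty}\int_{\real^n}g(x)F(Nx)\,dx=\av F\int_{\real^n}g\,dx\ ,
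\qquad g\in L^1(\real^n)\ ,\label{fejer}\\
\noalign{\vskip6pt}
\av{(M_\varphi F)^p}\le C_p(\varphi)^p\,\av{F^p}\ .\label{transfer}
\end{gather}

\begin{thm}\label{conv}
{\bf (convolution estimate)}
Let $E\subset\real^n$ be a measurable periodic set with density
$w=\av{\chi_E}$, $0<w<1$. Suppose that $0\le\kappa\le1$ and
\begin{equation}\label{kappa}
\inf_{t>0}\ (\varphi_t*\chi_E)(x)\le\kappa\qquad\text{for almost every }x\in E\ .
\end{equation}
Then
\begin{gather}
C_p(\varphi)\ge D_{w,\kappa}\ ,\label{lower}\\
\noalign{\vskip6pt}
D_{w,\kappa}=\kappa+(1-\kappa)\,\frac{w}{(1-w)^{1/p}-(1-w)}\ .\notag
\end{gather}
\end{thm}

\begin{proof}
Assume that $C_p(\varphi)$ is finite. All periodic functions in the proof are
bounded, non-negative, and have the same lattice of periods as $E$.

\step{1}
Let $F$ be periodic and $0<s\le\av F$. For positive integers $N$ set
\begin{equation*}
f_N(x)=s\,\chi_E(x)+\chi_{E^c}(x)\,F(Nx)\ .
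\end{equation*}
These functions are periodic and uniformly bounded. By \eqref{fejer},
\begin{equation}\label{moments}
\av{f_N}\to ws+(1-w)\av F\ ,\qquad \av{f_N^p}\to ws^p+(1-w)\av{F^p}\ .
\end{equation}
The claim is that
\begin{equation}\label{insert}
\liminf_{N\to\infty}\ \av{(M_\varphi f_N)^p}
\ge w\big[\kappa s+(1-\kappa)\av F\big]^p+(1-w)\av{(M_\varphi F)^p}\ .
\end{equation}

On $E$ use averages at a fixed scale. For each $t$ and $x$, \eqref{fejer} gives
\begin{equation*}
(\varphi_t*f_N)(x)\to\av F-\big(\av F-s\big)\,(\varphi_t*\chi_E)(x)\ .
\end{equation*}
By \eqref{kappa}, $\liminf M_\varphi f_N\ge\kappa s+(1-\kappa)\av F$ almost
everywhere on $E$. Fatou's lemma then gives the first term of \eqref{insert}.

On $E^c$ use averages at scales of order $1/N$. For every $t>0$,
\begin{equation*}
\begin{split}
(\varphi_{t/N}*f_N)(x)
&\ge\int_{\real^n}\varphi_t(y)\,\chi_{E^c}(x-y/N)\,F(Nx-y)\,dy\\
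\noalign{\vskip6pt}
&\ge(\varphi_t*F)(Nx)-\|F\|_\infty\,(\varphi_{t/N}*\chi_E)(x)\ .
\end{split}
\end{equation*}
Since $\varphi_{t/N}*\chi_E\to\chi_E$ in $L^1$ over a period, the last term
tends to zero in mean on $E^c$. Let $T$ be a finite set of scales and
$G=\max_{t\in T}\varphi_t*F$. Then
\begin{equation*}
\liminf_{N\to\infty}\ \av{\chi_{E^c}(M_\varphi f_N)^p}
\ge\lim_{N\to\infty}\av{\chi_{E^c}\,G(N\,\cdot)^p}=(1-w)\av{G^p}\ .
\end{equation*}
The function $\varphi_t*F$ is continuous in $t$, so $G$ increases to
$M_\varphi F$ as $T$ exhausts the positive rationals. This proves
\eqref{insert}.

\step{2}
Set $m_j=w(1-w)^j$ for $j\ge0$, so that $\sum m_j=1$. For a positive
non-decreasing sequence $s=(s_j)_{j\ge0}$ define
\begin{equation*}
(Ls)_j=\kappa\,s_j+(1-\kappa)\sum_{i\ge0}m_i\,s_{i+j+1}\ .
\end{equation*}
Suppose that $s_j$ is constant for $j\ge J$. Then for every $\varepsilon>0$
there is a periodic function $F$ with
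\begin{equation}\label{induct}
\av F=\sum m_js_j\ ,\quad
\av{F^p}\le\sum m_js_j^p+\varepsilon\ ,\quad
\av{(M_\varphi F)^p}\ge\sum m_j(Ls)_j^p-\varepsilon\ .
\end{equation}
This follows by induction on $J$. For $J=0$ one has $Ls=s$, and the constant
$F=s_0$ will do. For $J\ge1$ choose $F$ to satisfy \eqref{induct} for the
shifted sequence $(s_1,s_2,\dots)$, with the same $\varepsilon$. Then
$\av F\ge s_0$ and $\kappa s_0+(1-\kappa)\av F=(Ls)_0$. Apply Step~1 with the
constant $s_0$. Because $L$ commutes with the shift, $m_0=w$ and
$m_{j+1}=(1-w)m_j$, relations \eqref{moments} and \eqref{insert} give
\eqref{induct} for $f_N$ in the limit $N\to\infty$, with error
$(1-w)\varepsilon$. Multiply $f_N$ by the constant that makes its mean equal
to $\sum m_js_j$. This constant tends to one, so \eqref{induct} holds for
large $N$.

From \eqref{transfer} and \eqref{induct},
\begin{equation}\label{seq}
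\sum m_j(Ls)_j^p\le C_p(\varphi)^p\sum m_js_j^p\ .
\end{equation}
Monotone convergence, applied to the sequences $s_{\min(j,J)}$, extends
\eqref{seq} to every positive non-decreasing sequence.

\step{3}
Let $\Gamma$ be the subgroup of $\real_+$ generated by $1-w$, with counting
measure. For $t=(1-w)^j\le1$ set $k(t)=t^{1/p}s_j$. Then
$t^{1/p}(Ls)_j=(\psi*k)(t)$, where the convolution is on $\Gamma$ and
\begin{equation*}
\psi(1)=\kappa\ ,\qquad
\psi\big((1-w)^{-i}\big)=(1-\kappa)\,w\,(1-w)^{i/p'\,-\,1}\quad(i\ge1)\ ,
\end{equation*}
with $\psi(t)=0$ for $t<1$. Inequality \eqref{seq} now reads
\begin{equation*}
\|\psi*k\|_{L^p(\Gamma\cap(0,1])}\le C_p(\varphi)\,\|k\|_{L^p(\Gamma\cap(0,1])}\ .
\end{equation*}
It remains to see that the constant $\|\psi\|_{L^1(\Gamma)}$ from Young's
inequality is approached within the admissible class. For
$0<\varepsilon<1/p$ the function $k(t)=t^\varepsilon$ has finite norm and
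comes from an increasing sequence. It satisfies
\begin{equation*}
\psi*k=\Big(\sum_{u\in\Gamma}\psi(u)\,u^{-\varepsilon}\Big)\,k
\qquad\text{on }\Gamma\cap(0,1]\ .
\end{equation*}
Letting $\varepsilon\to0$,
\begin{equation*}
C_p(\varphi)\ge\|\psi\|_{L^1(\Gamma)}
=\kappa+(1-\kappa)\,\frac{w\,(1-w)^{-1/p}}{1-(1-w)^{1/p'}}=D_{w,\kappa}\ .
\qedhere
\end{equation*}
\end{proof}

Only sparse sets $E$ will be used. Since
$(1-w)^{1/p}-(1-w)=\frac w{p'}\big(1-\frac w{2p}\big)+O(w^3)$, one has
\begin{equation}\label{expand}
D_{w,\kappa}=p'+\frac1{p-1}\Big(\frac w2-\kappa\Big)+O(w^2)
\end{equation}
as $w\to0$, uniformly for $0\le\kappa\le w$.

\begin{cor}\label{all}
For every probability density $\varphi$ on $\real^n$, $C_p(\varphi)\ge p'$.
\end{cor}

\noindent
Indeed, \eqref{fejer} shows that $\varphi_t*\chi_E\to w$ pointwise as
$t\to\infty$, for any periodic set. So one may take $\kappa=w$ in
Theorem~\ref{conv} and let $w\to0$.

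\begin{thm}\label{line}
{\bf (centered maximal operator on the line)}
For $f\in L^p(\real)$ and $1<p<\infty$
\begin{equation}\label{sharp}
\|Mf\|_{L^p(\real)}\le\frac p{p-1}\,\|f\|_{L^p(\real)}\ .
\end{equation}
The constant is optimal, and the inequality is strict unless $f=0$.
\end{thm}

\begin{proof}
A centered average is the mean of two one-sided averages, so
$Mf\le\frac12(M^+f+M^-f)$. Thus \eqref{sharp} follows from \eqref{oneside},
as is well known. Optimality is Corollary~\ref{all}.

Equality in \eqref{sharp} forces equality in \eqref{oneside}. By the case of
equality in H\"older's inequality (Appendix, section~1), $M^+f=p'|f|$ almost
everywhere. Set $d(\lambda)=|\{M^+f>\lambda\}|$. Then \eqref{riesz} becomes
\begin{equation*}
\lambda\,d(\lambda)=(p-1)\int_\lambda^\infty d(u)\,du\ ,
\end{equation*}
whose solutions are $d(\lambda)=c\lambda^{-p}$. This is compatible with
$M^+f\in L^p(\real)$ only if $c=0$.
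\end{proof}

By strict concavity, the quotient in \eqref{dgs} is less than $\tau^{-1/p}$.
Hence $c_p<p'$, and the conjecture of \cite{DGS} fails for every $p$. For
example $c_2=3^{3/4}/\sqrt2=1.61\ldots$, while the norm on $L^2(\real)$ is $2$.
Iterating \eqref{sharp} in each variable and testing on product functions
gives the following.

\begin{cor}\label{strong}
The maximal operator over centered rectangles with sides parallel to the axes
has norm $(p')^n$ on $L^p(\real^n)$.
\end{cor}

\begin{thm}\label{semigroup}
{\bf (heat and Poisson maximal operators)}
Let $n\ge1$ and $\varphi=\int_0^\infty\gamma_s\,d\nu(s)$, where $\nu$ is a
probability measure on $(0,\infty)$. Then $C_p(\varphi)=p'$. In particular,
the heat and Poisson maximal operators have norm $p'$ on $L^p(\real^n)$.
\end{thm}

\begin{proof}
Here $M_\varphi f\le M_\gamma f$, so \eqref{heat} gives the upper bound and
Corollary~\ref{all} gives the lower bound. The Poisson kernel has the stated
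form by subordination.
\end{proof}

These results might suggest that $p'$ is also the norm of $M$ in every
dimension. By \eqref{expand}, this fails as soon as there are sparse sets for
which $\kappa/w$ stays below a constant less than $1/2$. That is a packing
problem. The line is exactly the borderline case, and in every higher
dimension the geometry of numbers supplies such sets.

\begin{thm}\label{bodies}
{\bf (convex bodies)}
Let $K\subset\real^n$ be a convex body symmetric about the origin, with
$n\ge2$. Then for every $1<p<\infty$
\begin{equation}\label{strict}
C_p(K)>\frac p{p-1}\ .
\end{equation}
\end{thm}

\begin{proof}
The Minkowski-Hlawka theorem \cite{Hl} states that if $n\ge2$ and
$|K|<2\zeta(n)$, then some lattice $\Lambda$ of determinant one has
$K\cap\Lambda=\{0\}$. Dilating $K$ does not change $M_K$, so assume that
$2<|K|<2\zeta(n)$ and fix such a lattice. For small $\rho>0$ let
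\begin{equation*}
E=\Lambda+\rho K\ .
\end{equation*}
The translates of $\rho K$ are disjoint, so $w=\rho^n|K|$.

Let $x\in z+\rho K$ with $z\in\Lambda$. If $x+(1-2\rho)K$ meets $z'+\rho K$
with $z'\in\Lambda$, then $z'-z\in K$ by convexity and symmetry, and so
$z'=z$. The part of $E$ inside $x+(1-2\rho)K$ therefore has measure at most
$|\rho K|$. This means that \eqref{kappa} holds with
$\kappa=\rho^n(1-2\rho)^{-n}$. By \eqref{lower} and \eqref{expand},
\begin{equation*}
C_p(K)\ge p'+\frac{\rho^n}{p-1}\Big(\frac{|K|}2-\frac1{(1-2\rho)^n}\Big)
+O(\rho^{2n})\ .
\end{equation*}
Since $|K|>2$, the right side exceeds $p'$ for small $\rho$.
\end{proof}

The bound is explicit. For $p=2$ one has
$D_{w,\kappa}=1+(1-\kappa)/\sqrt{1-w}$. Discs of radius $0.08$ centered on the
hexagonal lattice of minimal distance one show that the norm of $M$ on
$L^2(\real^2)$ exceeds $2.002$.

For balls the excess over $p'$ disappears in high dimensions. Let $\sigma_r$
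be normalized surface measure on the sphere of radius $r$, and for Schwartz
functions set $Sf=\sup_{r>0}|f*\sigma_r|$. Write $S_{n,p}$ for the norm of $S$
on $L^p(\real^n)$.

\begin{thm}\label{limit}
{\bf (high dimensions)}
For every radial probability density $\varphi$ on $\real^n$,
\begin{equation}\label{lim}
p'\le C_p(\varphi)\le S_{n,p}\ ,\qquad\text{and}\qquad
\lim_{n\to\infty}S_{n,p}=\frac p{p-1}\ .
\end{equation}
In particular, the norm of $M$ on $L^p(\real^n)$ tends to $p/(p-1)$.
\end{thm}

\begin{proof}
A radial density is an average of the measures $\sigma_r$, so
$M_\varphi f\le Sf$ for non-negative Schwartz functions. Such functions
determine $C_p(\varphi)$, as one sees by restricting first to finitely many
scales. The lower bound is Corollary~\ref{all}. The comparison of spheres with
Gaussians, due to Ciccone and Wr\'obel and proved in section~3 of the
Appendix, gives $S_{n,p}\le C_p(\gamma)+o(1)$. Now apply \eqref{heat}.
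\end{proof}

There is a companion problem in the opposite direction: is
$\|Mf\|_p\ge A\|f\|_p$ for some $A>1$? Ivanisvili and Zbarsky \cite{IZ} proved
this on the line for $p<2$, and Zbarsky \cite{Zb} proved it for all $p$ when
$n=1$ or $2$. For $n\ge3$ the operator $M$ has fixed points in $L^p$ when
$p>n/(n-2)$ (Korry \cite{Ko}), and the range of validity was left
undetermined. Here too the matter is decided on the multiplicative group,
now in the level variable of the distribution function. The estimate is a
good-$\lambda$ inequality in the sense of Burkholder and Gundy \cite{BG}.

\begin{thm}\label{reverse}
{\bf (reverse maximal inequality)}
Let $n\ge3$ and $1<p<\infty$. There is a constant $A=A(n,p)>1$ such that
\begin{equation}\label{rev}
\|Mf\|_{L^p(\real^n)}\ge A\,\|f\|_{L^p(\real^n)}\qquad\text{for all }f\in L^p(\real^n)
\end{equation}
if and only if $p<n/(n-2)$.
\end{thm}

\begin{proof}
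Let $p<q<n/(n-2)$. Take $f\ge0$ and set $g=Mf-f\ge0$. Write $A_rf(x)$ for the
average of $f$ over $B(x,r)$, so that $A_rf\le f+g$ for all $r$. Constants $c$
depend only on $n$, $p$ and $q$. Fix $\lambda>0$ and $R>6^n$, and set
$\varepsilon=R^{1-q}$.

Decompose the open set $\{Mf>\lambda\}$ into Whitney cubes. Let $Q$ be one of
them, with center $x_Q$ and diameter $\ell$. There is a point $z$ within
distance $4\ell$ of $Q$ at which $Mf(z)\le\lambda$. It follows that
\begin{equation*}
\int_{B(x_Q,6\ell)}f\,dx\le c\lambda\ell^n\ ,\qquad
A_rf(x)\le6^n\lambda\quad\text{for }x\in Q,\ r\ge\ell\ .
\end{equation*}
So at points of $Q$ where $Mf>R\lambda$, one also has
$M(f\chi_{B(x_Q,2\ell)})>R\lambda$.

Suppose that $Mg\le\varepsilon\lambda$ at some point of $Q$. Then
$\int_{B(x_Q,6\ell)}g\,dx\le c\varepsilon\lambda\ell^n$. After rescaling,
Lemma~\ref{split} below gives a function $v$ with
\begin{equation*}
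\int_{B(x_Q,2\ell)}|v|^q\,dx\le c\lambda^q\ell^n\ ,\qquad
\int_{B(x_Q,2\ell)}|f-v|\,dx\le c\varepsilon\lambda\ell^n\ .
\end{equation*}
The $L^q$ and weak $L^1$ bounds for $M$ yield
\begin{equation*}
\big|Q\cap\{Mf>R\lambda\}\big|\le c\,(R^{-q}+\varepsilon R^{-1})\,|Q|
=2c\,R^{-q}|Q|\ .
\end{equation*}
All remaining cubes lie in $\{Mg>\varepsilon\lambda\}$. Summing over the cubes,
\begin{equation}\label{goodlambda}
\big|\{Mf>R\lambda\}\big|\le cR^{-q}\big|\{Mf>\lambda\}\big|
+\big|\{Mg>R^{1-q}\lambda\}\big|\ .
\end{equation}
For the function $\lambda^p|\{Mf>\lambda\}|$ this is a convolution inequality
on $\real_+$, whose kernel is a point mass of size $cR^{p-q}$. Integration
against Haar measure gives
\begin{equation*}
\|Mf\|_p^p\le cR^{p-q}\|Mf\|_p^p+R^{pq}\|Mg\|_p^p\ .
\end{equation*}
Fix $R$ with $cR^{p-q}\le1/2$. Since $\|Mf\|_p$ is finite,
$\|f\|_p\le\|Mf\|_p\le c\|g\|_p$. Then \eqref{rev} follows from
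$(Mf)^p\ge f^p+g^p$.

For the converse, $u=(1+|x|^2)^{-(n-2)/2}$ is superharmonic, so $Mu=u$. This
rules out \eqref{rev} for $p>n/(n-2)$. For $p=n/(n-2)$ take
$f=u\chi_{B(0,r)}$ with $r$ large. Then $Mf\le u$ everywhere, and
$Mf\le cr^2|x|^{-n}$ for $|x|>2r$. Hence $\|Mf\|_p^p\le\|f\|_p^p+c$, while
$\|f\|_p\to\infty$ as $r\to\infty$.
\end{proof}

\begin{lem}\label{split}
Let $n\ge3$, $1<q<n/(n-2)$ and $0<\varepsilon\le1$, and write $B_r=B(0,r)$.
Suppose that $f,g\ge0$ are locally integrable, $A_rf\le f+g$ for all $r$,
$\int_{B_6}f\le1$ and $\int_{B_6}g\le\varepsilon$. Then there is a function
$v$ with
\begin{equation*}
\|v\|_{L^q(B_2)}\le c\ ,\qquad\|f-v\|_{L^1(B_2)}\le c\,\varepsilon\ ,
\end{equation*}
where $c$ depends only on $n$ and $q$.
\end{lem}

\begin{proof}
Fix $\eta\in C_c^\infty(B_5)$ with $0\le\eta\le1$ and $\eta=1$ on $B_3$. For
$0<r\le1$ one has $|\eta-A_r\eta|\le cr^2\chi_{B_6}$, and by hypothesis
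$|f-A_rf|\le f-A_rf+2g$. Therefore
\begin{equation}\label{L1}
\int_{B_3}|f-A_rf|\,dx\le\int f\,(\eta-A_r\eta)\,dx+2\varepsilon
\le cr^2+2\varepsilon\ .
\end{equation}
Now take $r=\sqrt\varepsilon$ and set
\begin{equation*}
v=\frac{2(n+2)}n\int_0^1(A_{\rho r}f)\,\rho\,(1-\rho^n)\,d\rho\ .
\end{equation*}
The weight has total mass one, so $\|f-v\|_{L^1(B_3)}\le c\varepsilon$ by
\eqref{L1}. The kernel
\begin{equation*}
h(x)=\frac1n\int_0^1\frac{\chi_{B_\rho}(x)}{|B_\rho|}\,\rho\,(1-\rho^n)\,d\rho
\end{equation*}
has radial derivative $-(|x|^{1-n}-|x|)/|S^{n-1}|$ in $B_1$ and vanishes
outside $B_1$. Hence $\Delta h=\chi_{B_1}/|B_1|-\delta_0$, and
\begin{equation*}
\Delta v=2(n+2)\,r^{-2}(A_rf-f)\ .
\end{equation*}
By \eqref{L1}, both $v$ and $\Delta v$ have norm at most $c$ in $L^1(B_3)$.
Because $|x|^{2-n}\in L^q(B_6)$, Young's inequality bounds the Newtonian
potential of $-\chi_{B_3}\Delta v$ in $L^q(B_3)$. The function $v$ differs from
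this potential by a function that is harmonic in $B_3$ and has bounded $L^1$
norm there. That difference is therefore bounded by $c$ on $B_2$.
\end{proof}

\begin{remark}
The constants in Theorems~\ref{line} and~\ref{semigroup} and in
Corollary~\ref{strong} are exact, as are the limit in Theorem~\ref{limit} and
the range in Theorem~\ref{reverse}. The norm of $M$ in a fixed dimension
$n\ge2$ is not found here, nor is the best value of $A$ in \eqref{rev}. The
near-extremal functions for \eqref{sharp} oscillate on many separated scales,
so there is no conflict with the theorem of \cite{GMM} for functions with one
peak.
\end{remark}

\section*{Appendix}

The known facts used above are proved here in the form in which they were
applied. The first section treats the two upper bounds, the second treats
periodic functions, and the third compares spherical and Gaussian averages.

\section*{1. Upper bounds}

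Identity \eqref{riesz} is F.~Riesz's rising sun lemma \cite{Ri}. Multiply it
by $p\lambda^{p-2}$ and integrate in $\lambda$. With H\"older's inequality,
\begin{equation*}
\|M^\pm f\|_p^p=p'\int_{\real}|f|\,(M^\pm f)^{p-1}\,dx
\le p'\,\|f\|_p\,\|M^\pm f\|_p^{p-1}\ .
\end{equation*}
The left side is finite by the ordinary maximal theorem, so \eqref{oneside}
follows. Equality requires $M^\pm f=p'|f|$ almost everywhere.

The argument for \eqref{heat} is Rota's \cite{Ro}. Let
$P_sf=\gamma_{\sqrt s}*f$, with $f\ge0$ bounded and of compact support. Let
$X_s$ be Brownian motion whose initial distribution is Lebesgue measure, and
fix $\tau>0$. The process $Y_s=(P_{\tau-s}f)(X_s)$, $0\le s\le\tau$, is a
martingale ending at $f(X_\tau)$. Apply Doob's inequality for each starting
point and integrate over the starting point. This gives
$\|\sup_sY_s\|_p\le p'\|f\|_p$. By symmetry of the heat kernel, the
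conditional expectation of $Y_s$ given $X_\tau$ is $(P_{2(\tau-s)}f)(X_\tau)$.
Conditional expectation is positive and contracts $L^p$, so
\begin{equation*}
\Big\|\sup_{0<s\le2\tau}P_sf\Big\|_p\le p'\|f\|_p\ .
\end{equation*}
Let $\tau\to\infty$, and pass to general $f$ by monotone convergence.

\section*{2. Periodic functions}

When $g$ is the characteristic function of a cube, \eqref{fejer} follows by
counting the periods of $F(N\,\cdot)$ inside the cube. Linear combinations of
such functions are dense in $L^1(\real^n)$ and $F$ is bounded, so
\eqref{fejer} holds in general.

For \eqref{transfer}, fix a finite set $T$ of scales and $\varepsilon>0$. There
is an $a>0$ such that for every $R>0$ and $t\in T$,
\begin{equation*}
\varphi_t*(F\chi_{B_{R+a}})\ge\varphi_t*F-\varepsilon\qquad\text{on }B_R\ .
\end{equation*}
Apply \eqref{max} to $F\chi_{B_{R+a}}$, divide the $p$-th powers by $|B_R|$,
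and let $R\to\infty$. The result is
\begin{equation*}
\Big\langle\big(\max_{t\in T}\varphi_t*F-\varepsilon\big)_+^p\Big\rangle
\le C_p(\varphi)^p\av{F^p}\ .
\end{equation*}
Now let $\varepsilon\to0$ and let $T$ exhaust the positive rationals.

\section*{3. Spheres and Gaussians}

For a Schwartz function $f$ set $u_t=f*\sigma_{t\sqrt n}-f*\gamma_t$ and
$Uf=\sup_{t>0}|u_t|$, so that $Sf\le M_\gamma f+Uf$. The fact needed in
Theorem~\ref{limit} is that the norm of $U$ on $L^p(\real^n)$ tends to zero as
$n\to\infty$ (compare \cite{CW}).

\step{1}
The first coordinate on the sphere of radius $\sqrt n$ has variance one and
density
\begin{equation*}
\omega_n(x)=b_n\,(1-x^2/n)_+^{(n-3)/2}\ ,\qquad b_n\to(2\pi)^{-1/2}\ .
\end{equation*}
Let $\omega$ be the standard Gaussian density on $\real$. The operator
$f\mapsto u_t$ has Fourier multiplier $a_n(2\pi t|\xi|)$, where
\begin{equation*}
a_n(s)=\int_\real e^{isx}(\omega_n-\omega)(x)\,dx\ .
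\end{equation*}
For $n\ge7$, both $\omega_n$ and $(x\omega_n)'$ are bounded in absolute value
by a fixed multiple of $(1+x^2)e^{-x^2/7}$. They converge pointwise to $\omega$
and $(x\omega)'$. By Plancherel's theorem, $a_n$ and $sa_n'$ tend to zero in
$L^2(\real)$. Also $a_n(0)=0$ and $|a_n'|\le2$, so both functions are bounded
by $2|s|$. Consequently
\begin{equation*}
\delta_n=\int_0^\infty\big(|a_n|^2+|sa_n'|^2\big)\,\frac{ds}s\ \to0\ .
\end{equation*}
Since $u_t\to0$ as $t\to0$,
\begin{equation*}
(Uf)^2\le\int_0^\infty\big(|u_t|^2+|t\,\partial_tu_t|^2\big)\,\frac{dt}t\ ,
\end{equation*}
and Plancherel's theorem on $\real^n$ gives $\|Uf\|_2^2\le\delta_n\|f\|_2^2$.

\step{2}
Stein's spherical maximal theorem \cite{St2} states that $S_{k,q}<\infty$ for
$k\ge3$ and $q>k/(k-1)$. For $n\ge k$, surface measure on $S^{n-1}$ is the
average over rotations of surface measure on a great sphere $S^{k-1}$. Hence
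$S_{n,q}\le S_{k,q}$. So for each $1<q<\infty$, the norm of $U$ on
$L^q(\real^n)$ is bounded uniformly for large $n$. If $p\ne2$, choose $q$ so
that $p$ lies strictly between $2$ and $q$. Linearize $U$ by a measurable
choice of $t$ from a finite set. The Riesz-Thorin theorem and Step~1 then show
that the norm of $U$ on $L^p(\real^n)$ tends to zero.

\end{document}
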